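\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\mbar}{{\overline{M}}}
\newcommand{\so}{{\mathcal{O}}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\st}{{\operatorname{st}}}
\newcommand{\ev}{{\operatorname{ev}}}
\newcommand{\kos}{{\operatorname{Kos}}}
\newcommand{\vso}{\mathcal{O}^{\operatorname{vir}}}

\begin{document}
\title[Quantum $K$-theory of complete intersections]
{Quantum $K$-Theory of Complete Intersections: Vanishing Theorems}
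\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\pp^n$ be a complete intersection, with arbitrary
singularities, whose degrees satisfy $\sum d_\alpha^2\le n$. We prove that
the virtual structure sheaf of $\mbar_{0,m}(X,e)$ has derived push-forward
$\so$ on $X^m\times\mbar_{0,m}$ once $e$ exceeds an explicit linear function
of $m$. This is a cohomological form of rational simple connectedness, valid
in the whole Tsen--Lang range and at every configuration of points. For
smooth $X$ it determines the genus zero quantum $K$-classes of large degree,
and the small quantum $K$-product is shown to be polynomial in the Novikov
variable.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the cohomology of the virtual structure sheaf
on spaces of rational curves. Quantum $K$-theory records its Euler
characteristics. For complete intersections of low degree we compute the
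cohomology itself.

Let us first recall the setting. The genus zero quantum $K$-invariants of a
smooth projective variety $X$, as defined by Lee \cite{Lee}, are the numbers
\[
 \la\gamma_1,\ldots,\gamma_m;\xi\ra_{0,m,e}
 =\chi\Bigl(\mbar_{0,m}(X,e),\ \vso\otimes\st^*\xi\otimes
   \bigotimes_i\ev_i^*\gamma_i\Bigr),
\]
where $\gamma_i\in K(X)$ and $\xi\in K(\mbar_{0,m})$. One reason given in
\cite{Lee} for introducing them is the geometry of the \emph{Gromov--Witten
loci} $\bigcap_i\ev_i^{-1}(x_i)$: for $X=\pp^1$ and many points, these
invariants show that the loci are not rational. In the opposite range, where
the degree is large compared with the number of points, one asks for which
$X$ the loci behave like rationally connected varieties.

For homogeneous spaces this question underlies the work of Buch, Chaput,
Mihalcea and Perrin \cite{BM} \cite{BCMP}, where the moduli spaces are smooth
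and a group acts transitively on $X$. For other varieties it is the problem
of (strong) \emph{rational simple connectedness} of de Jong and Starr
\cite{dJS}. Here one expects the second Chern character to play the role
which the first plays for rational connectedness. For a complete intersection
of degrees $d_1,\ldots,d_r$ in $\pp^n$, positivity of $\operatorname{ch}_2$
is the Tsen--Lang inequality
\begin{equation}\label{e:tl}
 d_1^2+\ldots+d_r^2\le n .
\end{equation}
Strong rational simple connectedness is proved in \cite{dJS} for smooth
complete intersections under a bound about twice as strict, and in
\cite{Starr} for general hypersurfaces satisfying \eqref{e:tl}. These results
concern a distinguished component of the moduli space and general points of
$X$.

Our main result, Theorem~\ref{t:main}, treats the whole moduli space, with
all its obstructed components. It says that for \emph{every} complete
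intersection satisfying \eqref{e:tl},
\[
 R(\ev\times\st)_*\,\vso_{\mbar_{0,m}(X,e)}=\so_{X^m\times\mbar_{0,m}}
\]
in the derived category, as soon as $e$ is at least an explicit multiple of
$m-2$. The scheme $X$ may be singular, reducible or non-reduced. It follows
that every Gromov--Witten locus is non-empty and connected in these degrees.
For smooth $X$ it follows that
\[
 \la\gamma_1,\ldots,\gamma_m;\xi\ra_{0,m,e}
 =\chi(\gamma_1)\cdots\chi(\gamma_m)\,\chi(\xi)
\]
for all classes $\gamma_i$, primitive ones included. The same method shows
that the small quantum $K$-ring of $X$ is defined over the polynomial ring
(Theorem~\ref{t:finite}), a property known for homogeneous spaces by
\cite{BCMP} \cite{Kato} \cite{ACT}. It also gives a virtual Kodaira vanishing
theorem for the cotangent line, and identifies exactly the multidegrees for
which $R\ev_*\vso=\so_X$ holds on $\mbar_{0,1}(X,e)$ for all $e$
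(Theorem~\ref{t:kodaira}).

The proof contracts the bubbles of a stable map to $\pp^n$, one degree at a
time, until a projective bundle over $(\pp^n)^m$ remains. Each contraction
has weighted projective fibres. The virtual structure sheaf is a Koszul
complex, and it survives a contraction if the equations have smaller total
weight than the variables. The difference of the two totals is a quadratic
function of the degree of the bubble, with leading coefficient
$\operatorname{ch}_2(X)$.

Several ingredients are borrowed. The contractions of unmarked tails are
those of Musta\c{t}\u{a}--Musta\c{t}\u{a} \cite{MM}, Toda \cite{Toda} and
Ciocan-Fontanine--Kim \cite{CK}. The weight estimate is a simple case of the
principle behind Teleman's quantization theorem \cite{Tel} and
Halpern-Leistner's windows \cite{HL}. At the level of $K$-classes, the
one-point calculation recovers the quantum Lefschetz theorem of
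Givental--Tonita \cite{GT}, in which the sum of squares of the degrees
already appears; see also \cite{ZZ}. Complete intersection models for
Gromov--Witten loci of small degree occur in \cite{dJS}. The additional steps
taken here are the passage to complexes, the contraction of bubbles which
carry a marked point, and the extension over the boundary of $\mbar_{0,m}$.

Our results are cohomological. We do not prove that the Gromov--Witten loci
are rationally connected, and we do not treat varieties with positive
$\operatorname{ch}_2$ other than complete intersections.

\section{Virtual structure sheaf as a complex}

\subsection{Complete intersections}
We work over $\cc$. Let $\pp=\pp(V)$ with $\dim V=n+1$. Let
$F_1,\ldots,F_r$ be a regular sequence of forms of degrees $d_\alpha\ge2$,
with $1\le r<n$, and let $X$ be their zero scheme. We regard $F=(F_\alpha)$
as a section of $N=\bigoplus_\alpha\so(d_\alpha)$. Put
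\[
 c=n+1-\sum d_\alpha,\qquad \sigma=n+1-\sum d_\alpha^2,\qquad
 h_j=\frac{\sigma j^2+cj}{2}-1 .
\]
If $X$ is smooth and $H$ is the hyperplane class, then $c_1(X)=cH$ and
$\operatorname{ch}_2(X)=\sigma H^2/2$. Inequality \eqref{e:tl} reads
$\sigma\ge1$. We also use the slightly weaker condition
\begin{equation}\label{e:weak}
 \sigma\ge0,\quad\text{and $X$ is not a quadric surface.}
\end{equation}
Note that $h_1=\sigma-1+\sum\binom{d_\alpha}{2}$. Hence \eqref{e:weak} holds
if and only if $h_j\ge1$ for all $j\ge1$. It implies $c\ge3$.

\subsection{Koszul complexes}\label{ss:koszul}
For a section $s$ of a vector bundle $E$, let $\kos(E,s)$ be the Koszul
complex, with $\wedge^lE^\vee$ in degree $-l$. A map $E\to E''$ taking $s$ to
$s''$ induces a map $\kos(E'',s'')\to\kos(E,s)$. If $E\to E''$ is surjective
with kernel $E'$, this map is the first step of a finite filtration of
$\kos(E,s)$ with quotients
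\begin{equation}\label{e:filt}
 \kos(E'',s'')\otimes\wedge^l{E'}^\vee[l],\qquad l\ge0 .
\end{equation}

Let $\pi$ and $f$ be the universal curve and the universal map over the
smooth stack $\mbar_{0,m}(\pp,e)$. The bundle $\ce=\pi_*f^*N$ has the section
$s=f^*F$, whose zero locus is $\mbar_{0,m}(X,e)$.

\begin{definition*}
The \emph{virtual structure sheaf} is the complex $\vso=\kos(\ce,s)$.
\end{definition*}

Its cohomology sheaves are coherent sheaves on $\mbar_{0,m}(X,e)$. When $X$
is smooth, their alternating sum is the $K$-class defined in \cite{Lee}. This
follows from the functoriality property in \cite[Section~2.4]{Lee} and the
compatibility of obstruction theories proved in \cite{KKP}. When
$\mbar_{0,m}(X,e)$ has the expected dimension, $\vso$ is a resolution of its
structure sheaf.

Evaluation at the marked points gives $\ce\to\bigoplus_i\ev_i^*N$. As
$\kos(N,F)$ resolves $\so_X$, we obtain natural maps
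\[
 \so_{X^m}\to R\ev_*\vso,\qquad
 \so_{X^m\times\mbar_{0,m}}\to R(\ev\times\st)_*\vso .
\]

\begin{convention}
An equality such as $R\ev_*\vso=\so_{X^m}$ means that the natural map is an
isomorphism in the derived category of $\pp^m$. From now on $\pp^m$ denotes
the product of $m$ copies of $\pp$, except that $\pp^1$ denotes the
projective line when it occurs as a domain.
\end{convention}

The pair $(\ce,s)$ is compatible with pull-back by forgetful maps. We will
combine this with the fact that $R\rho_*\so=\so$ when $\rho$ is a family of
nodal curves of genus zero, or a proper birational morphism of smooth
Deligne--Mumford stacks.

\subsection{Preliminaries on weighted projective stacks}
Let $\Pi$ be a weighted projective stack of positive dimension, and let $W$
be the sum of its weights. Then $\omega_\Pi=\so(-W)$. The bundle $\so(b)$ has
no higher cohomology for $b>-W$, and no cohomology at all for $-W<b<0$.

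\begin{lemma}\label{l:contraction}
Let $\rho:Y\to Y'$ be a proper birational morphism of smooth
Deligne--Mumford stacks. Assume that $\rho$ is an isomorphism over an open
substack $U$ whose complement has codimension at least two. Assume that the
reduced fibre over each point outside $U$ is a product
$\Pi=\prod_\nu\Pi_\nu$ of weighted projective stacks, whose normal bundle is
an extension of $\bigoplus_\nu\so_{\Pi_\nu}(-1)$ by a trivial bundle.

Let $\cg$ and $\cg'$ be vector bundles on $Y$ and $Y'$, identified over $U$.
If the restriction of $\cg$ to each $\Pi$ has a filtration with quotients
$\boxtimes_\nu\so(b_\nu)$, where $-W_\nu<b_\nu\le0$, then $R\rho_*\cg=\cg'$.
\end{lemma}

\begin{proof}
We may replace $Y'$ by an \'etale chart. The symmetric powers of the conormal
bundle of $\Pi$ are filtered by line bundles $\boxtimes\so(l_\nu)$ with
$l_\nu\ge0$. Since $b_\nu>-W_\nu$, the bundle $\cg$ has no higher cohomology
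on any infinitesimal neighborhood of $\Pi$. By the theorem on formal
functions, $R^i\rho_*\cg=0$ for $i>0$.

By adjunction $\omega_Y|_\Pi=\boxtimes\so(1-W_\nu)$. Since $b_\nu\le0$, the
same argument applies to $\cg^\vee\otimes\omega_Y$. Grothendieck duality then
shows that
\[
 R\mathcal{H}om(\rho_*\cg,\omega_{Y'})=R\rho_*(\cg^\vee\otimes\omega_Y)
\]
is concentrated in degree zero. As $Y'$ is smooth, $\rho_*\cg$ is locally
free. It agrees with $\cg'$ outside codimension two, hence everywhere.
\end{proof}

The lemma applies term by term to complexes of vector bundles. Differentials,
and maps between such complexes, are determined by their restrictions to $U$.

\begin{lemma}\label{l:fibration}
Let $q:Y\to S$ be a locally trivial fibration over a smooth variety, whose
fibre is a weighted projective stack of positive dimension and total weight
$W$. Let $E\to q^*E_0$ be a surjection of vector bundles taking a section $s$
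to $q^*s_0$. Suppose that on each fibre the surjection splits, and that its
kernel $E'$ is a sum of line bundles $\so(w_l)$ with $w_l\ge1$. Put
$\iota=W-\sum w_l$.
\begin{enumerate}
\item If $\iota\ge1$, then $\kos(E_0,s_0)\to Rq_*\kos(E,s)$ is an
isomorphism.
\item If a line bundle $M$ restricts to $\so(-k)$ on the fibres, with
$0<k<\iota$, then $Rq_*(\kos(E,s)\otimes M)=0$.
\item Let $\iota\le0$ and let $x$ be a zero of $s_0$. Suppose that the zero
locus of $s$ in $q^{-1}(x)$ is empty, or contains a point at which some
section of $\so(1)$ is non-zero. Then the map in {\rm(1)} is not an
isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
On a fibre, $\wedge^l{E'}^\vee$ is a sum of line bundles $\so(-b)$ with
$l\le b\le W-\iota$. Thus (1) and (2) follow from \eqref{e:filt}.

For (3) take the derived fibre at $x$. There $\kos(E,s)$ becomes
$\kos(E',s)$ tensored with the exterior algebra of $E_{0,x}^\vee$. So it
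suffices to show that $\cc\to R\Gamma(\kos(E',s))$ is not an isomorphism. If
the zero locus is empty, the target vanishes. In general the cone of this map
is, up to shift, the complex of top cohomology groups of the bundles
$\wedge^l{E'}^\vee$. By Serre duality this complex is dual to the part of
degree $-\iota$ of the graded Koszul complex of $s$. The zeroth homology of
that part is the part of degree $-\iota$ of the homogeneous coordinate ring
modulo $(s)$. It contains a non-zero power of the given section of $\so(1)$.
\end{proof}

\section{Contractions}

Fix $e\ge1$ and distinct points $p_1,\ldots,p_m$ of the projective line,
where $m\ge0$. Let $G$ be the stack of $m$-pointed genus zero stable maps to
$\pp^1\times\pp$ of degree $(1,e)$ whose $i$-th marked point lies over $p_i$.
For $m\ge3$ this is the fibre of $\st:\mbar_{0,m}(\pp,e)\to\mbar_{0,m}$ over
$(\pp^1;p_1,\ldots,p_m)$. In this section we compare $G$ with the variety
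\[
 B=\bigl\{([u],x_1,\ldots,x_m)\in
 \pp\bigl(H^0(\pp^1,\so(e))\otimes V\bigr)\times\pp^m
 \ \big|\ u(p_i)\in x_i\bigr\}.
\]
Here $x_i$ is viewed as a line in $V$, and $u(p_i)$ may be zero.

\subsection{Moduli spaces of quasimaps}
Consider the following data:
\begin{itemize}
\item a connected nodal curve $C$ of genus zero, a map $C\to\pp^1$ of degree
one, and smooth points $y_i\in C$ over $p_i$;
\item a line bundle $A$ of degree $e$ on $C$ and a section
$u\in H^0(A)\otimes V$ which vanishes only at finitely many smooth points,
the \emph{base points};
\item points $x_i\in\pp$ with $u(y_i)\in A_{y_i}\otimes x_i$.
\end{itemize}
The component which dominates $\pp^1$ is the \emph{main component}, and the
others are \emph{bubbles}. A bubble with exactly one node is a \emph{marked
tail} if it carries some $y_i$, and an \emph{unmarked tail} otherwise.

\begin{definition*}
$Y^{a,b}$ is the stack of such data satisfying:

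1. Every bubble with exactly two special points has positive degree.

2. Unmarked tails have degree $>a$, and base points other than the $y_i$ have
length $\le a$.

3. Marked tails have degree $>b$, and $u$ vanishes to order $\le b$ at each
$y_i$.
\end{definition*}

\begin{proposition}\label{p:tower}
There is a sequence of birational morphisms of smooth proper
Deligne--Mumford stacks over $\pp^m$,
\begin{equation}\label{e:tower}
 G=Y^{0,0}\to Y^{1,0}\to\ldots\to Y^{e,0}\to Y^{e,1}\to\ldots\to Y^{e,e}=B.
\end{equation}
The map to $Y^{j,0}$ replaces each unmarked tail of degree $j$ by a base
point of length $j$. The map to $Y^{e,j}$ does the same for marked tails.
\end{proposition}

\begin{proof}
The stack $\mathfrak B$ of curves $(C\to\pp^1,y_i)$ is smooth, and its
boundary is a normal crossing divisor with one branch for each node. Indeed,
after marking the preimages of three general points, it is locally a fibre of
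the stabilization map $\mathfrak M_{0,m+3}\to\mbar_{0,m+3}$ over a smooth
curve. The bundle $A$ has non-negative degree on every component, so
$H^1(A)=0$. If $y_i$ is not a base point, then $x_i$ is determined by $u$.
Let $Z$ be the sum of those $y_i$ which are base points. Then $A(-Z)$ also
has non-negative degree on every component, so $H^0(A)\to A|_Z$ is
surjective. The incidence conditions are therefore transversal, and each
stack in \eqref{e:tower} is smooth over $\mathfrak B$. The locus with no
bubbles and no base points is dense in each of them.

The stack $Y^{a,0}$ is the closed substack, given by the condition that $y_i$
lie over $p_i$, of the $m$-pointed graph space of $\epsilon$-stable quasimaps
to $\pp$ with $\epsilon=1/a$. These graph spaces are proper Deligne--Mumford
stacks, and they are related by the stated contractions, which extend to the
universal curves \cite{CKM} \cite{CK} \cite{Toda}.

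The second half of \eqref{e:tower} reduces to the same facts. Choose $J>e$
and replace $A$ by $A(J\sum y_i)$, adding a base point of length $J$ at each
$y_i$. The conditions defining $Y^{e,b}$ become those of
$\epsilon$-stability, with $\epsilon=1/(J+b)$, for an unmarked graph quasimap
of degree $e+mJ$. Let $\mathcal C$ be the universal curve of that graph space.
Then $Y^{e,b}$ is identified with a substack of $\mathcal C^m\times\pp^m$,
where the power is a fibre power. It is cut out by asking that $y_i$ lie over
$p_i$, that the section vanish to order at least $J$ at $y_i$, and that the
incidence conditions hold. These conditions are closed, since base points
avoid the nodes. The contraction from $\epsilon=1/(J+j-1)$ to
$\epsilon=1/(J+j)$ preserves them on a dense open substack, hence everywhere.
It gives $Y^{e,j-1}\to Y^{e,j}$.
\end{proof}

\subsection{The construction of the Koszul complex}
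On each stack in \eqref{e:tower} write locally $u(y_i)=\lambda_ix_i$, and let
$t_i$ be a coordinate on the curve vanishing at $y_i$. Let $\tilde C$ be the
blow-up of the universal curve along the ideals $(t_i,\lambda_i)$. Locally it
is given by $t_iT_0=\lambda_iT_1$. It is a flat family of nodal curves, with
an additional component at $y_i$ wherever $\lambda_i=0$. Let $\tilde A$ be the
pull-back of $A$ twisted by the ideal of the exceptional divisor. It has
degree one on each new component and non-negative degree on the old ones.
The section $u=\lambda_ix_i+t_ig$ lifts to the section
$\tilde u=T_0x_i+T_1g$ of $\tilde A\otimes V$. At the point $T_1=0$ it takes
the value $x_i$.

We obtain a vector bundle with a section,
\[
 \ce=\bigoplus_\alpha\tilde\pi_*\tilde A^{d_\alpha},\qquad s=F(\tilde u),
\]
and a map $\ce\to\bigoplus_iN_{x_i}$ taking $s$ to $(F(x_i))_i$. Put
$\vso=\kos(\ce,s)$. If $b=0$, then $\tilde C=C$, so on $G$ this is the complex
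of Section~\ref{ss:koszul}. The formation of $\ce$ commutes with base change.
Over any base on which the $\lambda_i$ are non-zero-divisors,
\begin{equation}\label{e:ideal}
 \tilde\pi_*\tilde A^d=\bigl\{\text{sections of $A^d$ lying in
 $(t_i,\lambda_i)^d$ for all $i$}\bigr\}.
\end{equation}

Finally, let $\Delta_i$ be the sum of the divisor $\lambda_i=0$ and of the
boundary divisor formed by the nodes which separate $y_i$ from the main
component.

\begin{proposition}\label{p:comparison} \textbf{(Comparison)}
Assume \eqref{e:weak}, and let $\rho:G\to B$ be the composition
\eqref{e:tower}. Then
\[
 R\rho_*\vso_G=\vso_B,\qquad
 R\rho_*\bigl(\vso_G(-\Delta_i)\bigr)=\vso_B(-\Delta_i).
\]
The first identification respects the natural maps from $\so_{X^m}$.
\end{proposition}

The next two subsections prove this for each arrow of \eqref{e:tower}.

\subsection{Unmarked tails}\label{ss:unmarked}
Consider $Y^{j-1,0}\to Y^{j,0}$. It is an isomorphism over the quasimaps with
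no base point of length $j$. Take a point of $Y^{j,0}$ whose base points of
length $j$ are $z_1,\ldots,z_k$. A preimage is obtained by removing these base
points and attaching a tail of degree $j$ at each $z_\nu$. If the node is at
$t=\infty$, such a tail is a polynomial
\begin{equation}\label{e:tail}
 u_0t^j+u_1t^{j-1}+\ldots+u_j,\qquad u_l\in V,
\end{equation}
with $u_0\ne0$ prescribed by the gluing. It must not be of the form
$u_0(t-t_0)^j$, and it is taken modulo affine changes of $t$. A unique
translation puts $u_1$ in a fixed complement of $\cc u_0$. Scaling then acts
on $u_l$ with weight $l$. The tails at $z_\nu$ therefore form the stack
\[
 \Pi_\nu=\pp(1^n,2^{n+1},\ldots,j^{n+1}),\qquad W=(n+1)\binom{j+1}{2}-1,
\]
where exponents denote multiplicities. The cotangent line of the tail at the
node is $\so(1)$.

The product $\Pi=\prod\Pi_\nu$ maps to the boundary stratum with $k$ labeled
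tails. That stratum is a locally trivial $\Pi$-fibration over the smooth stack
of the remaining data, and $\Pi$ is a fibre. The stratum is in turn unramified
over $Y^{j-1,0}$, with normal bundle the sum of the smoothing lines of the $k$
nodes. Hence $\Pi$ is unramified over $Y^{j-1,0}$, and its normal bundle is an
extension of $\bigoplus\so_{\Pi_\nu}(-1)$ by a trivial bundle. The map from
$\Pi$ to the fibre of the contraction is proper and is an equivalence on
$\cc$-points. So $\Pi$ is the reduced fibre. The exceptional fibres have
positive dimension, so their image has codimension at least two. Thus
Lemma~\ref{l:contraction} is available.

Along $\Pi$ the complement of the tails is constant. Restriction to it gives a
trivial quotient of $\ce|_\Pi$. The kernel consists of sections on the tails
which vanish at the nodes. For a form of degree $d$ these are the polynomials
of degree less than $dj$, and the coefficient of $t^{dj-l}$ has weight $l$.
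Each tail thus contributes
$\bigoplus_\alpha\bigoplus_{l=1}^{d_\alpha j}\so(l)$. We have
\begin{equation}\label{e:hj}
 W-\sum_\alpha\binom{d_\alpha j+1}{2}=h_j .
\end{equation}
If $h_j\ge1$, every $\wedge^l\ce^\vee$ satisfies the hypothesis of
Lemma~\ref{l:contraction}. The bundle $\so(\Delta_i)$ is trivial on $\Pi$,
because the nodes which it involves belong to the constant part of the curve.
This proves Proposition~\ref{p:comparison} for these arrows.

\subsection{Marked tails}
The arrow $Y^{e,0}\to Y^{e,1}$ is an isomorphism. Its inverse sends
$(C,A,u,x_i)$ to $(\tilde C,\tilde A,\tilde u)$, and $\lambda_i$ is the
smoothing parameter of the new node. This isomorphism preserves $\ce$, $s$ and
$\Delta_i$.

Now consider $Y^{e,j-1}\to Y^{e,j}$ with $j\ge2$. The fibre has one factor for
each marked point $y_i$ at which $u$ vanishes to order exactly $j$. The factor
parameterizes tails \eqref{e:tail} with the marked point at $t=0$. The
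conditions are $u_j=\lambda x_i$ and $(u_1,\ldots,u_j)\ne0$, and only scalings
of $t$ remain. So the factor is
\[
 \Pi_\nu=\pp(1^{n+1},\ldots,(j-1)^{n+1},j),\qquad W=(n+1)\binom j2+j,
\]
where $\lambda$ is the coordinate of weight $j$. The reduced fibre and its
normal bundle are found exactly as in Section~\ref{ss:unmarked}.

Again $\ce|_\Pi$ is an extension of a trivial bundle by the sections on the
tails which vanish at the nodes. By \eqref{e:ideal}, for a form of degree $d$
these have the basis
\[
 \lambda^{d-l}t^l\quad(0\le l\le d),\qquad t^l\quad(d<l<dj).
\]
The corresponding summands are $\so(l(j-1))$ and $\so(dj-l)$. Their degrees
are non-negative, with sum
\[
 (j-1)\binom{d+1}{2}+\binom{d(j-1)}{2}=d^2\binom j2 .
\]
On the factor belonging to $y_i$, the divisor $\lambda=0$ has degree $j$ and
the divisor of the node has degree $-1$. So $\so(-\Delta_i)$ has degree $1-j$
there. It is trivial on the other factors. All degrees which occur in
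$\wedge^l\ce^\vee$ or in $\wedge^l\ce^\vee(-\Delta_i)$ are therefore at most
zero and at least
\[
 -\sum_\alpha d_\alpha^2\binom j2-(j-1)=-W+1+\sigma\binom j2 .
\]
Since $\sigma\ge0$, Lemma~\ref{l:contraction} applies. This completes the
proof of Proposition~\ref{p:comparison}. \qed

\section{Vanishing theorems}

\subsection{Smooth domains}
Put
\[
 \iota(m,e)=\sigma e+c-mh_1 .
\]

\begin{proposition}\label{p:fixed} \textbf{(Fixed domain)}
Assume \eqref{e:weak} and $e\ge\max(m,1)$. Then $R\ev_*\vso_G=\so_{X^m}$ if
and only if $\iota(m,e)\ge1$. If $\iota(m,e)\ge2$, then
$R\ev_*(\vso_G(-\Delta_i))=0$ for each $i$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:comparison} we may work on $B$. It is the
projectivization of a bundle of rank $W=(n+1)(e+1)-nm$ over $\pp^m$. On a
fibre the $\lambda_i$ are independent linear forms, and $\Delta_i$ is the
hyperplane $\lambda_i=0$.

Let $d=d_\alpha$. As $e\ge m$, the first $d$ Taylor coefficients at the points
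$p_i$ are independent functionals on $H^0(\pp^1,\so(de))$. By
\eqref{e:ideal}, the coefficient of $t_i^l$ is required to be divisible by
$\lambda_i^{d-l}$. On a fibre we get
\[
 \tilde\pi_*\tilde A^d=
 \bigl(\so\oplus\so(1)\oplus\ldots\oplus\so(d-1)\bigr)^{\oplus m}
 \oplus\so(d)^{\oplus(de+1-dm)} .
\]
The trivial summands are the values at the marked points. So
Lemma~\ref{l:fibration} applies to $\ce\to\bigoplus_iN_{x_i}$, with
\[
 \iota=W-\sum_\alpha\Bigl(m\binom{d_\alpha}{2}
 +d_\alpha(d_\alpha e+1-d_\alpha m)\Bigr)=\iota(m,e).
\]
All weights of the fibre equal one, so the alternative in part (3) of that
lemma always holds.
\end{proof}

\subsection{At most two points}

\begin{theorem}\label{t:two}
Assume \eqref{e:weak}. If $m\le2$ and $e\ge\max(m,1)$, then
\[
 R\ev_*\vso_{\mbar_{0,m}(X,e)}=\so_{X^m}.
\]
For all $m\ge0$ and $e\ge1$ one has $R\Gamma(\mbar_{0,m}(X,e),\vso)=\cc$.
\end{theorem}

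\begin{proof}
Let $m\le2$. The stack $\mbar_{0,3}(\pp,e)$ is the stack $G$ for three points.
Forgetting points maps it birationally to the stack $G$ for $m$ points. It
also maps to $\mbar_{0,m}(\pp,e)$ by a composition of universal curves. Both
maps push $\vso$ forward to $\vso$. Since
\[
 \iota(m,e)\ge\iota(2,e)=\sigma(e-1)+2,
\]
the first assertion follows from Proposition~\ref{p:fixed}. The second follows
from the case $m=0$ by forgetting all marked points.
\end{proof}

\subsection{Nodal domains}
We come to the main result.

\begin{theorem}\label{t:main}
Let $X\subset\pp^n$ be any complete intersection with
$\sum d_\alpha^2\le n$, and put $\kappa=\lceil h_1/\sigma\rceil$. If $m\ge3$
and $e\ge3\kappa(m-2)$, then
\[
 R(\ev\times\st)_*\vso_{\mbar_{0,m}(X,e)}=\so_{X^m\times\mbar_{0,m}} .
\]
\end{theorem}

For a stable $m$-pointed curve $C$, let $M_C(e)$ be the fibre over $C$ of the
morphism $\st:\mbar_{0,m}(\pp,e)\to\mbar_{0,m}$, which is flat \cite{KB}. Let
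$v(C)$ be $m$ plus twice the number of nodes. Then $v(C)\le3(m-2)$. Call a
perfect complex $\cv$ on $\pp$ \emph{null} if
$R\Gamma(\pp,\cv\otimes\so_X)=0$.

\begin{lemma}\label{l:null}
Let $e\ge\kappa v(C)$, and let $\cv_1,\ldots,\cv_m$ be perfect complexes on
$\pp$, one of which is null. Then
\[
 R\Gamma\Bigl(M_C(e),\ \vso\otimes\bigotimes_i\ev_i^*\cv_i\Bigr)=0 .
\]
\end{lemma}

\begin{proof}
Note first that $\kappa\ge1$, and that $j\ge\kappa k$ implies
$\iota(k,j)\ge c\ge2$. For smooth $C$ the lemma therefore follows from
Proposition~\ref{p:fixed} and the K\"unneth formula.

We proceed by induction on the number of nodes. The dual tree of a singular
$C$ has at least two leaves. Choose a leaf component $C'$ which does not carry
the null complex, and let $C''$ be the rest of the curve. Mark the node on
both. With $k=v(C')$ we have $v(C)=k+v(C'')$.

This node determines a boundary divisor of $\mbar_{0,m}$. Its preimage in
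$\mbar_{0,m}(\pp,e)$ is a reduced normal crossing divisor $D_0+\ldots+D_e$.
Here $D_j$ is the fibre product over $\pp$ of two spaces of stable maps, of
degree $j$ on the side of $C'$ and $e-j$ on the other side. The structure
sheaf of this divisor has a filtration with quotients
\[
 \so_{D_j}(-D_0-\ldots-D_{j-1}),\qquad 0\le j\le e.
\]
They are flat over the boundary divisor, so the filtration restricts to
$M_C(e)$. The $j$-th quotient becomes the line bundle $\so(-\Delta)$ on
\[
 M_{C'}(j)\times_\pp M_{C''}(e-j),
\]
where $\Delta$ is the divisor in the first factor on which the gluing point is
not on the main component. It suffices to prove the vanishing for each
quotient.

Let $\ce'$ and $\ce''$ be the bundles $\ce$ of the two factors. On the fibre
product, $\ce$ surjects onto $\ce'$ with kernel pulled back from the second
factor, and onto $\ce''$ with kernel pulled back from the first. The two
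evaluation maps to $\pp$ are flat by homogeneity, so base change applies to
them.

Suppose that $j\ge\kappa k$. Filter $\vso$ as in \eqref{e:filt}, using
$\ce\to\ce'$. Each resulting term is the tensor product of a complex pulled
back from the second factor with the pull-back of
\[
 \vso_{M_{C'}(j)}(-\Delta)\otimes\bigotimes_{i\in C'}\ev_i^*\cv_i .
\]
The push-forward of this last complex to $\pp$ is zero by
Proposition~\ref{p:fixed}. So the term has no cohomology.

Suppose that $j<\kappa k$. Then $e-j\ge\kappa v(C'')$. By induction, the
push-forward to $\pp$ of
\[
 \vso_{M_{C''}(e-j)}\otimes\bigotimes_{i\in C''}\ev_i^*\cv_i
\]
has no cohomology after tensoring with any perfect complex, so it is zero. We
conclude as before, now using $\ce\to\ce''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\mathcal K$ be the cone of the natural map. It is a perfect complex on
$\pp^m\times\mbar_{0,m}$, and it suffices to show that its derived restriction
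$\mathcal K_C$ to $\pp^m\times\{C\}$ vanishes for every $C$.

For $a\ge0$ the bundle $\so_X(a)$ has no higher cohomology, since $c>0$, and
its sections lift to $\pp$. Choose a subspace $S_a\subset H^0(\pp,\so(a))$
mapping isomorphically to $H^0(X,\so_X(a))$. The two-term complex
$S_a\otimes\so\to\so(a)$ is null. These complexes for $1\le a\le n$, together
with $\so$, generate the derived category of $\pp$. So we need only show that
\[
 R\Gamma\bigl(\pp^m,\ \mathcal K_C\otimes
 (\cv_1\boxtimes\ldots\boxtimes\cv_m)\bigr)=0
\]
when each $\cv_i$ is null or equal to $\so$.

If some $\cv_i$ is null, both the source and the target of the natural map
have zero cohomology, the latter by Lemma~\ref{l:null}. If all $\cv_i$ equal
$\so$, the assertion is that $R\st_*\vso=\so$. Keeping three marked points
gives a proper birational morphism of smooth stacks
\[
 \mbar_{0,m}(\pp,e)\to\mbar_{0,3}(\pp,e)\times\mbar_{0,m},
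\]
and $\vso$ is pulled back from the first factor. Therefore
\[
 R\st_*\vso=R\Gamma(\mbar_{0,3}(X,e),\vso)\otimes\so=\so
\]
by Theorem~\ref{t:two}.
\end{proof}

\subsection{The cotangent line}
In this subsection no inequality on the degrees is assumed. Let $\cl$ be the
cotangent line bundle on $\mbar_{0,1}(X,e)$.

\begin{theorem}\label{t:kodaira}
Let $e\ge1$, and suppose that $h_j\ge1$ for $1\le j<e$. Then
\[
 R\ev_*(\vso\otimes\cl^{-k})=0\qquad\text{for }0<k<h_e,
\]
and $R\ev_*\vso=\so_X$ if and only if $h_e\ge1$.

Consequently $R\ev_*\vso_{\mbar_{0,1}(X,e)}=\so_X$ for all $e\ge1$ if and only
if $\sum d_\alpha^2\le n+1$ and $X$ is not a quadric surface.
\end{theorem}

\begin{proof}
Contract the unmarked tails of degrees $1,\ldots,e-1$ in
$\mbar_{0,1}(\pp,e)$, through the smooth proper stacks of one-pointed
$\epsilon$-stable quasimaps \cite{MM} \cite{Toda}. The fibres are those of
Section~\ref{ss:unmarked}, and $\cl$ is trivial on them. Since $h_j\ge1$ for
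$j<e$, Lemma~\ref{l:contraction} shows that each step preserves
$\vso\otimes\cl^{-k}$.

In the last stack the curve is irreducible. Placing the marked point at
infinity, its objects are the polynomials \eqref{e:tail} with $j=e$. It is
thus a locally trivial fibration over $\pp$ with fibre
$\pp(1^n,2^{n+1},\ldots,e^{n+1})$. On the fibres $\cl=\so(1)$ and
$\ce=\bigoplus_\alpha\bigoplus_{l=0}^{d_\alpha e}\so(l)$, the summands with
$l=0$ giving the surjection to $N$. By \eqref{e:hj},
Lemma~\ref{l:fibration} applies with $\iota=h_e$.

It remains to check the alternative in part (3) of that lemma. For $e=1$ all
weights equal one. For $e\ge2$ we have $h_1\ge1$, so by the case $e=1$ every
point $[u_0]$ of $X$ lies on a line in $X$. Let $u_0$ and $u_1$ span this
line, with $u_1$ in the chosen complement. Then $(u_0t+u_1)t^{e-1}$ is a zero
of $s$ with a non-zero coordinate of weight one.

For the last assertion, if \eqref{e:weak} fails, apply the first part to the
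least $e$ with $h_e\le0$.
\end{proof}

\begin{remark}
The bound $n$ in Theorem~\ref{t:main} cannot be replaced by $n+1$. If
$\sigma=0$ and $X$ is not a quadric surface, then $\iota(4,e)=4-c\le0$. By
Proposition~\ref{p:fixed} the conclusion fails for $m=4$ and every $e\ge4$.
\end{remark}

\section{Gromov--Witten loci and quantum $K$-ring}

Throughout this section we assume \eqref{e:tl}.

\subsection{Gromov--Witten loci}

\begin{corollary}
Let $m\ge3$ and $e\ge3\kappa(m-2)$. Every fibre of
$\mbar_{0,m}(X,e)\to X^m\times\mbar_{0,m}$ is non-empty and connected, and so
is every Gromov--Witten locus $\bigcap_i\ev_i^{-1}(x_i)$.
\end{corollary}

\begin{proof}
The fibres are non-empty because the push-forward of $\vso$ is supported on
all of $X^m\times\mbar_{0,m}$. Pass to the henselization of
$\pp^m\times\mbar_{0,m}$ at a point. A disconnected fibre would split the sheaf
of differential graded algebras $\vso$ into two factors, each with a non-zero
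unit. This would give a non-trivial idempotent in a local ring, by
Theorem~\ref{t:main}. The last assertion follows since $\mbar_{0,m}$ is
connected.
\end{proof}

\begin{corollary}
Let $X$ be a general hypersurface of degree $d$ in $\pp^n$, with $d^2\le n$.
Then $H^i(\mbar_{0,m}(X,e),\so)=0$ for $i>0$ and $e\ge1$. If $m\ge3$ and
$e\ge3\kappa(m-2)$, the locus $Z=\bigcap_i\ev_i^{-1}(x_i)$ of general points
satisfies $H^0(Z,\so_Z)=\cc$ and $H^i(Z,\so_Z)=0$ for $i>0$.
\end{corollary}

\begin{proof}
For a general hypersurface with $n\ge d+2$, the moduli space has the expected
dimension \cite{RY}, so $\vso=\so$. Apply Theorems~\ref{t:two} and
\ref{t:main}, generic flatness, and $R\Gamma(\mbar_{0,m},\so)=\cc$.
\end{proof}

\subsection{Quantum $K$-invariants}
From here on $X$ is smooth, and $K(X)$ may be either the algebraic or the
topological $K$-group. As $\dim X\ge3$, there is a single Novikov variable $Q$.

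\begin{corollary}
Let $m\ge3$ and $e\ge3\kappa(m-2)$. For all $\gamma_i\in K(X)$ and
$\xi\in K(\mbar_{0,m})$,
\[
 \la\gamma_1,\ldots,\gamma_m;\xi\ra_{0,m,e}
 =\chi(\mbar_{0,m},\xi)\prod_{i=1}^m\chi(X,\gamma_i).
\]
Also $\la\gamma_1,\gamma_2\ra_{0,2,e}=\chi(X,\gamma_1)\chi(X,\gamma_2)$ for
all $e\ge2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{t:main} and d\'evissage, the class of $\vso$ pushes forward to
the class of $\so$ in the Grothendieck group of $X^m\times\mbar_{0,m}$. The
same holds in topological $K$-homology by \cite{BFM}. Now use the projection
formula. For two points use Theorem~\ref{t:two}.
\end{proof}

\subsection{Finiteness of the quantum $K$-ring}
The corollary shows that the three-point invariants are non-zero in all large
degrees. Nevertheless the small quantum product has only finitely many terms.

\begin{theorem}\label{t:finite}
Let $X\subset\pp^n$ be a smooth complete intersection with
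$\sum d_\alpha^2\le n$. For $\gamma_1,\gamma_2\in K(X)$, the coefficient of
$Q^e$ in the small quantum product $\gamma_1*\gamma_2$ vanishes whenever
$e\ge3$ and $\iota(3,e)\ge2$. In particular $\gamma_1*\gamma_2$ is a
polynomial in $Q$ of degree less than $3\kappa$.
\end{theorem}

\begin{proof}
On $\mbar_{0,3}(X,e)$ define
\[
 T_e=\ev_{3*}(\ev_1^*\gamma_1\cdot\ev_2^*\gamma_2\cdot\vso),\qquad
 T^\circ_e=\ev_{3*}(\ev_1^*\gamma_1\cdot\ev_2^*\gamma_2\cdot\vso(-\Delta_3)).
\]
Let $\Phi_0$ be the identity, and for $j\ge1$ let
$\Phi_j(\gamma)=\ev_{2*}(\ev_1^*\gamma\cdot\vso)$, computed on
$\mbar_{0,2}(X,j)$. The operator $\sum Q^j\Phi_j$ represents the quantum
metric, and the product of \cite[Section~5.1]{Lee} at $t=0$ is characterized
by
\[
 \Bigl(\sum_jQ^j\Phi_j\Bigr)(\gamma_1*\gamma_2)=\sum_eQ^eT_e .
\]
Write $\Delta_3=D_0+\ldots+D_{e-1}$, where the curves in $D_j$ have degree $j$
on the side of the first two marked points. Filter $\so_{\Delta_3}$ as in the
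proof of Lemma~\ref{l:null}. The cutting edges axiom
\cite[Section~3.3]{Lee} then gives
\[
 T_e=\sum_{j=0}^e\Phi_{e-j}(T_j^\circ).
\]
Hence $\gamma_1*\gamma_2=\sum_eQ^eT_e^\circ$; compare \cite{BM} for
homogeneous spaces. If $e\ge3$ and $\iota(3,e)\ge2$, the push-forward of
$\vso(-\Delta_3)$ to $X^3$ is zero by Proposition~\ref{p:fixed}. Thus
$T_e^\circ=0$.
\end{proof}

For example, a cubic hypersurface in $\pp^n$ has $\iota(3,3)=n-8$. For
$n\ge10$ all structure constants of its small quantum $K$-ring are polynomials
of degree at most two in $Q$.

\end{document}
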